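\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ee}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\ue}{u_\ee}
\newcommand{\de}{\delta_\ee}
\newcommand{\Te}{T_\ee^*}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defi}{Definition}
\newtheorem{rem}{Remark}

\title{Global strong solutions for rotating fluids in convex containers with large well-prepared initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Navier-Stokes-Coriolis system with no-slip walls in a smooth, strictly convex container without any symmetry. Every smooth geostrophic initial velocity, whatever its size, is shown to generate a global strong solution when the Rossby number $\ee$ is small. Waves of size $\ee^{\frac16+}$ may be added to the data. The solution follows Greenspan's spin-down law up to the equator, with an explicit rate. The proof relies on a regularity criterion which involves only the length $\ee^{\frac13}$ and holds in every smooth container.
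\end{abstract}

\section{Introduction}

\subsection{Rotating fluids in a container}

Let $D\subset\R^3$ be a bounded domain with $C^\infty$ boundary, filled with a viscous fluid which rotates rapidly around the vertical axis. With the viscosity normalized to $1$, the velocity solves
\begin{equation}
\begin{cases}
\pa_t\ue+\ue\cdot\n\ue-\Delta\ue+\frac1\ee e_3\wedge\ue=-\n p_\ee,\\
\dv\ue=0,\qquad {\ue}_{|\pa D}=0,\\
{\ue}_{|t=0}=u_{0,\ee}.
\end{cases}
\tag{$RF_\ee$}\label{RF}
\end{equation}
The small parameter $\ee$ is both the Rossby and the Ekman number.

In the absence of walls, fast rotation is known to give global strong solutions for large data. This is due to Babin, Mahalov and Nicolaenko \cite{BMN} on the torus, to Chemin, Desjardins, Gallagher and Grenier \cite{CDGG,CDGGbook} in the whole space, and to Gallay and Roussier-Michon \cite{GR} in a vertically periodic layer. Recent results of this kind \cite{FWW,LLS} are also set in domains without boundary. All these proofs use that the penalized operator commutes with derivatives. When it does not, even a lifespan independent of $\ee$ is hard to obtain, see \cite{MP}.

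With no-slip walls, Ekman layers between flat plates are well understood \cite{GM,R1,CDGGbook}. Curved walls have been studied for a vertical cylinder \cite{BDG}, a ball \cite{R2} and a topography \cite{CFG}, through convergence results in the energy space. To our knowledge, whether fast rotation gives global regularity for large data in a container with curved walls and no symmetry has remained open, even for well-prepared data.

There are two obstacles. The Ekman layers have an enstrophy of order $\ee^{-\frac12}$, so the classical Sobolev estimates are not uniform in $\ee$. Moreover, reflections on a sloping wall change the wavelength of inertial waves and can drive them to small scales (see \cite{CS,DWZ} for two-dimensional models).

In this article we answer the question for well-prepared data in strictly convex containers, and for a large class of such data in arbitrary containers. We do not answer it for ill-prepared data of order one.

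\subsection{Strong solutions, geostrophic flows and limit system}

We write $x=(x',z)$ and $\n^\perp=(-\pa_2,\pa_1)$. The inward unit normal is $n$, and $\cV$ is the space of divergence-free fields of $H^1_0(D)$. We use a smooth function $d$, equal to the distance to $\pa D$ in a collar $\{d<5d_0\}$ where normal coordinates are valid, and at least $5d_0$ elsewhere. The norm of $L^2(D)$ is written $\|\cdot\|$.

\begin{defi}
A vector field is \emph{admissible} if it is smooth on $\overline D$, divergence-free and tangent to $\pa D$. It is \emph{geostrophic} (or well-prepared) if, in addition, its vector product with $e_3$ is a gradient.
\end{defi}

For fixed $\ee$ the Coriolis term is a bounded perturbation, and the $L^p$ theory of \cite{GiM} applies. Admissible data give a unique maximal strong solution $\ue\in C([0,\Te[;L^p)$, for all $3<p<\infty$. It is smooth on $]0,\Te[\times\overline D$, it satisfies the energy equality, and
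\begin{equation}
\Te<\infty\ \Longrightarrow\ \lim_{t\to\Te}\|\n\ue(t)\|=\infty.\label{blow}
\end{equation}
It is also bounded on $]0,T]\times D$ for $T<\Te$. Indeed the Stokes semigroup is bounded on bounded solenoidal tangent fields \cite{AG}, and the Duhamel term is bounded because $\ue$ and $t^{\frac12}\n\ue$ are bounded in $L^p$ for large $p$.

Assume now that $D$ is \emph{strictly convex}, by which we mean that $\pa D$ has positive Gauss curvature. Then
$$D=\{x'\in\omega,\ f_-(x')<z<f_+(x')\},\qquad f_\pm=m\pm\tfrac12h,$$
where $h$ is the height of the fluid column. By the Malgrange preparation theorem, $m$ and $g=h^2$ are smooth on $\overline\omega$, with $g=0$ and $\n g\ne0$ on $\pa\omega$. The part of $\pa D$ above $\pa\omega$ is the \emph{equator}. As the Hessian of $h$ is negative definite, $g$ has a single critical point, which is a nondegenerate maximum. We set
$$V=\n^\perp g,\qquad \bV=(V,V\cdot\n m).$$
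The orbits of $V$ are the level curves of $h$, and by the Morse lemma their period is a smooth function on $\overline\omega$. We denote by $\langle F\rangle$ the time average of $F$ over these orbits.

A geostrophic field does not depend on $z$, and tangency to both graphs forces its stream function to be a function of $g$. So the geostrophic fields are exactly
$$\bar u_0=a_0\bV,\qquad a_0\in C^\infty(\overline\omega),\quad V\cdot\n a_0=0.$$
Let $n_3^\pm$ be the vertical component of $n$ on the graph of $f_\pm$. Greenspan \cite{Gr} derived formally that Ekman friction damps each level curve at its own rate:
\begin{equation}
\bar u_\ee(t)=e^{-rt/\sqrt\ee}a_0\bV,\qquad
r=\frac{\big\langle|\bV|^2\big(|2n_3^+|^{-\frac12}+|2n_3^-|^{-\frac12}\big)\big\rangle}{h\,\langle|\bV|^2\rangle}.\label{limit}
\end{equation}
Near the maximum of $g$, both averages are smooth functions of $g$ with a simple zero, so $r$ is smooth in $\omega$. It blows up like $h^{-\frac32}$ at the equator.

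\subsection{Statement of the results}

\begin{thm}[Convex containers]\label{Th1}
Let $D$ be smooth and strictly convex, and let $\bar u_0$ be any geostrophic field. For any $\gamma\in[0,\frac1{28}]$, $\eta>0$ and $C_0\ge1$, there exist an integer $k$ (depending only on $\eta$) and $\ee_0,C>0$ with the following property. Let $\ee\in]0,\ee_0]$ and
$$u_{0,\ee}=\ee^{-\gamma}\bar u_0+w_{0,\ee},$$
where $w_{0,\ee}$ is admissible and satisfies
\begin{itemize}
\item[$(H_1)$] $\|w_{0,\ee}\|\le C_0\ee^{\frac16+\eta}$,
\item[$(H_2)$] $\|w_{0,\ee}\|_{C^j}\le C_0\ee^{-1-\frac j3}$ for $0\le j\le k+1$.
\end{itemize}
Then $\Te=+\infty$ and
$$\|\ue-\ee^{-\gamma}\bar u_\ee\|_{L^\infty(\R_+;L^2)}\le C\big(\ee^{\frac3{14}-\gamma}+\|w_{0,\ee}\|\big).$$
\end{thm}

Convexity is only used to describe the equator and the critical points of $h$. It can be dropped for data supported away from such sets.

\begin{thm}[Arbitrary containers]\label{Th2}
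Let $D$ be any smooth bounded domain. Let $f_-<f_+$ be smooth functions on an open set $\omega\subset\R^2$, whose graphs lie in $\pa D$ and enclose a region contained in $D$. Define $h,m,g,V,\bV,r$ as above, and assume that $\omega$ is a union of closed orbits of $V$, none of them reduced to a point. Then the conclusions of Theorem \ref{Th1} hold for $\bar u_0=a_0\bV$ (extended by zero), for any $a_0\in C_c^\infty(\omega)$ such that $V\cdot\n a_0=0$.
\end{thm}

Both results follow from an energy estimate and from the next criterion.

\begin{thm}[One-scale regularity criterion]\label{Th3}
Let $D$ be any smooth bounded domain, $\eta\in]0,1]$, $k=\lceil16/\eta\rceil$ and $C_0\ge1$. There exists $\ee_0>0$ such that the following holds for $\ee\le\ee_0$. If $u_{0,\ee}$ is admissible, if $\|u_{0,\ee}\|_{C^j}\le C_0\ee^{-1-\frac j3}$ for $j\le k+1$, and if
\begin{equation}
\sup_{t<\Te}\big\|\big(|\ue(t)|-\ee^{-\frac13}\big)_+\big\|\le\ee^{\frac16+\eta},\label{crit}
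\end{equation}
then $\Te=+\infty$.
\end{thm}

\begin{rem}
\begin{enumerate}
\item The choice $\gamma=0$, $w_{0,\ee}=0$ covers every fixed geostrophic field. It need not vanish at the wall or near the equator.
\item The wave part may be large in $H^s$ for $s>\frac12$, but its energy has to be small. We do not claim that the exponents are optimal.
\item The lengths $\ee^{\frac13}$ in Theorem \ref{Th3} and $\ee^{\frac27}$ in the proof of Theorem \ref{Th1} are the widths of two of Stewartson's shear layers \cite{S1,S2}. A criterion at the Ekman length $\ee^{\frac12}$ would require the accuracy $\ee^{\frac14}$ in \eqref{crit}, which our approximation does not reach near the equator. The argument closes because $\frac3{14}>\frac16$.
\item Criteria in which a single wavenumber separates the inertial and dissipative ranges are classical without rotation, see for instance \cite{ChS}. The point here is to have one that is uniform in $\ee$ up to a curved wall.
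\end{enumerate}
\end{rem}

The general scheme is that of \cite{CDGG}: we subtract an essentially linear flow, which rotation makes small in a space-time norm, and we control the remainder. Section \ref{S2} does this in the energy space and deduces Theorems \ref{Th1} and \ref{Th2} from Theorem \ref{Th3}. Section \ref{S3} proves Theorem \ref{Th3} by a bootstrap on conormal derivatives, the class of derivatives used in \cite{MR} for the inviscid limit. The linear estimate needed there is proved in the appendix. The symbol $\lesssim$ hides constants independent of $\ee$ and of time.

\section{Proof of Theorems \ref{Th1} and \ref{Th2}}\label{S2}

Until Section \ref{Sgen}, $D$ is strictly convex. We set $M=\ee^{-\gamma}$ and $\kappa=\ee^{\frac17}$.

\subsection{Weighted classes}

Let $\mathcal D$ stand for smooth vector fields on $\overline\omega$ that are tangent to $\pa\omega$. We say that $F(t,x')$ belongs to $S^p$ if it vanishes for $h<\kappa$ and if, for all $j$ and $l$,
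$$|\pa_t^j\mathcal D^lF|\lesssim Mh^p\big(\sqrt\ee\,h^{\frac32}\big)^{-j}E,\qquad E=\exp\Big(-\frac{c\,t}{\sqrt\ee\,h^{3/2}}\Big).$$
The constant $c>0$ may change from line to line. A function on $\pa D$ is in $S^p$ if its restrictions to both graphs are. We will use the following rules.
\begin{itemize}
\item The class $S^p$ is preserved by $V\cdot\n$, by the flow $\Phi_s$ of $V$ for bounded $s$, and by multiplication by smooth functions of $(x',h)$. Such functions include $n$ and the positive functions $|n_3^\pm|/h$.
\item A horizontal derivative maps $S^p$ to $S^{p-2}$. A smooth vector field on $\pa D$ maps $S^p$ to $S^{p-1}$, because $g=4(z-m)^2$ on $\pa D$.
\item If $Y\in S^{p-2}$ is a horizontal field and $Y\cdot\n g\in S^p$, then $\dv Y\in S^{p-2}$. To see this, decompose $Y$ along $\n g$ and $V$ near $\pa\omega$.
\item Since $\sqrt\ee\,\kappa^{-\frac72}=1$, we have $\sqrt\ee\,S^{-\frac72}\subset S^0$.
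\end{itemize}
Let $\chi_0$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty[$. Since $r\gtrsim h^{-\frac32}$ and $|\mathcal D^lr|\lesssim h^{-\frac32}$,
$$a=M\chi_0(h/\kappa)\,a_0\,e^{-rt/\sqrt\ee}\in S^0,\qquad \ee\,\pa_ta\in\sqrt\ee\,S^{-\frac32}.$$
The main term of the approximation is $U_0=a\bV$, which is geostrophic at each time.

\subsection{Boundary layers}

Points of the collar are written $y+d\,n(y)$ with $y\in\pa D$. In this subsection $h$, $n$ and $E$ are evaluated at $y$. The thickness of the layer is
$$\ell=\sqrt\ee\,|n_3|^{-\frac12}\approx\sqrt\ee\,h^{-\frac12},$$
and $\ell\lesssim h$ when $h\ge\kappa$. We denote by $R$ the rotation $\operatorname{sgn}(n_3)\,n\wedge\cdot$ of the tangent plane, and by $\chi(d)$ a cut-off supported in the collar and equal to $1$ near the wall.

\begin{lem}\label{layer}
Let $A\in S^0$ be a tangent field on $\pa D$. Let $\Theta=\Theta_1+\Theta_2R$, where the scalar functions $\Theta_i$ decay exponentially with all their derivatives and $\Theta(0)=\mathrm{Id}$. Set $b=\Theta(d/\ell)A$ and $q=\int_0^\infty b\,\mathrm{d}d$. There is a smooth divergence-free field $B$, supported in the collar, such that
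$$B_{|\pa D}=A+(\dv_{\pa D}q)\,n,\qquad |B|+\sqrt\ee\,h^{\frac32}|\pa_tB|\lesssim MEe^{-cd/\ell},$$
and, for all $\varphi\in\cV$,
$$\int\n B:\n\varphi+\frac1\ee(e_3\wedge B)\cdot\varphi=\int\chi\big(-\pa_d^2b+\ell^{-2}Rb\big)\cdot\varphi+\int F:\n\varphi+G\cdot\frac\varphi d,$$
with $|F|+|G|\lesssim Mh^{-2}Ee^{-cd/\ell}$.
\end{lem}

\textbf{Proof:} Let $I=\chi\int_d^\infty b$, and let $J=\det(\mathrm{Id}+d\,\n n)$ be the Jacobian of the normal coordinates. Set
$$B=J^{-1}\big[-(\mathrm{Id}+d\,\n n)\,\pa_dI+(\dv_{\pa D}I)\,n\big].$$
In these coordinates the components of $JB$ are $(-\pa_dI,\dv_{\pa D}I)$. So $B$ is divergence-free and has the stated trace.

In the following bounds we omit the factor $MEe^{-cd/\ell}$. We have $B=\chi b+B'$ with $B'=O(\ell/h)$. Each normal derivative costs $1/\ell$ and each tangential derivative costs $1/h$, which gives the bounds on $B$ and shows that $\n B'$ and the tangential gradient of $b$ are $O(1/h)$. We put these two terms in $F$. An integration by parts in $d$ turns the rest of the viscous term into $-\chi\pa_d^2b\cdot\varphi$, up to $O(1/\ell)|\varphi|$.

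For the Coriolis term, we write
$$\ee^{-1}e_3\wedge b=\ell^{-2}Rb+\ee^{-1}\big((e_3\wedge b)\cdot n\big)n.$$
After multiplication by $\chi$, the last term equals $-\n\big(\ee^{-1}(e_3\wedge I)\cdot n\big)+O(\ee^{-1}\ell/h)$, and gradients are orthogonal to $\varphi$. Also $\ee^{-1}e_3\wedge B'=O(\ee^{-1}\ell/h)$.

Finally, writing $\varphi=d\cdot(\varphi/d)$ gains a factor $\ell$, and $\ee^{-1}\ell^2/h\approx h^{-2}$. $\blacksquare$

\medskip
The Ekman layer $B_0$ is given by Lemma \ref{layer} with
$$A=-U_0,\qquad\Theta(\zeta)=\exp\big(-\zeta(\mathrm{Id}+R)/\sqrt2\big).$$
Since $(\mathrm{Id}+R)^2=2R$, we have $-\pa_d^2b+\ell^{-2}Rb=0$. The flux is $q=-\frac{\ell a}{\sqrt2}(\bV-R\bV)$.

Let $Q_\pm$ be the horizontal part of $q/|n_3|$ on the graph of $f_\pm$, so that $\dv_{\pa D}q=|n_3|\dv Q_\pm$. Set $Q=Q_++Q_-$. The field $n\wedge(\n g,0)$ is tangent and its horizontal part is $n_3V$, so it equals $n_3\bV$. Hence $R\bV\cdot(\n g,0)=-|n_3||\bV|^2$, and
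\begin{equation}
Q_\pm\in\sqrt\ee\,S^{-\frac32},\qquad Q_\pm\cdot\n g=-\sqrt\ee\,a\,|\bV|^2\,|2n_3^\pm|^{-\frac12}\in\sqrt\ee\,S^{-\frac12}.\label{flux}
\end{equation}

\subsection{The interior corrector}

\begin{lem}\label{corr}
There is a divergence-free field $U_1=U'+(z-m)U''$, with $U',U''\in\sqrt\ee\,S^{-\frac72}$, such that $\pa_tU_0+\ee^{-1}e_3\wedge U_1$ is a gradient and $(U_1+B_0)\cdot n=0$ on $\pa D$.
\end{lem}

\textbf{Proof:} Let $\dot a=\pa_ta$ and $\alpha=-\ee\dot a\,V\cdot\n m$. For two functions $\psi,W$ of $(t,x')$ to be chosen, set $P=\alpha(z-m)+\psi$ and
$$U_1=\Big(-\ee\dot a\,\n g+\n^\perp P,\ \ \ee(z-m)\dv(\dot a\n g)+W\Big).$$
Then $\dv U_1=0$ and $e_3\wedge U_1+\n P=-\ee\,\pa_tU_0$. Writing $U_1^\flat$ for the horizontal part of $U_1$, the boundary conditions read
\begin{equation}
U_{1}\cdot e_3-U_1^\flat\cdot\n f_\pm=\pm\dv Q_\pm\qquad\text{at }z=f_\pm.\label{bc}
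\end{equation}
We use the condition at $z=f_-$ to define $W$. As $\dv U_1=0$, the other one is then equivalent to $\dv\big(\int_{f_-}^{f_+}U_1^\flat\,\mathrm{d}z+Q\big)=0$. Now
$$\int_{f_-}^{f_+}U_1^\flat\,\mathrm{d}z+Q=h\n^\perp\psi-Y,\qquad Y=\ee h\dot a\,\n g+h\alpha\n^\perp m-Q,$$
and $\dv(h\n^\perp\psi)=-V\cdot\n\psi/(2h)$. So we have to solve
\begin{equation}
V\cdot\n\psi=-2h\dv Y.\label{cohom}
\end{equation}
By \eqref{flux},
$$Y\cdot\n g=|\bV|^2\Big(\ee h\dot a+\sqrt\ee\,a\big(|2n_3^+|^{-\frac12}+|2n_3^-|^{-\frac12}\big)\Big).$$
The definition of $r$ says exactly that $\langle Y\cdot\n g\rangle=0$, that is, the flux of $Y$ through each orbit vanishes. By the Stokes and coarea formulas, $\langle\dv Y\rangle=0$. If $\tau$ is the period of the orbit, \eqref{cohom} is therefore solved by
$$\psi=-\frac{2h}\tau\int_0^\tau s\,(\dv Y)\circ\Phi_s\,\mathrm{d}s.$$

It remains to count the weights. We have $Y\in\sqrt\ee\,S^{-\frac32}$ and $Y\cdot\n g\in\sqrt\ee\,S^{-\frac12}$. Hence $\dv Y\in\sqrt\ee\,S^{-\frac52}$ and $\psi,\alpha\in\sqrt\ee\,S^{-\frac32}$. The coefficients of $U_1^\flat$ are then in $\sqrt\ee\,S^{-\frac72}$, while those of
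$$U_1^\flat\cdot\n g=-\ee\dot a|\n g|^2-V\cdot\n P$$
are in $\sqrt\ee\,S^{-\frac32}$. Since $\n f_-=\n m-\n g/(4h)$, \eqref{bc} gives $W\in\sqrt\ee\,S^{-\frac72}$. $\blacksquare$

\medskip
To cancel the tangential trace of $U_1$, we apply Lemma \ref{layer} once more, with
$$A=-U_1+(U_1\cdot n)n\in\sqrt\ee\,S^{-\frac72},\qquad\Theta(\zeta)=(1-\zeta)e^{-\zeta}.$$
This gives a layer $B_1$ with $q=0$, for which
$$d\,\big|-\pa_d^2b+\ell^{-2}Rb\big|\lesssim Mh^{-3}Ee^{-cd/\ell}.$$
We include this term in $G$. The approximate solution
$$U=U_0+U_1+B_0+B_1$$
belongs to $\cV$ at each time, and
\begin{equation}
\|U(t)\|_{L^\infty}\lesssim Me^{-ct/\sqrt\ee}.\label{Usup}
\end{equation}

\subsection{Estimates on $\de=\ue-U$}

We cut $D$ and $\pa D$ into dyadic zones $h\approx\lambda$, with $\kappa\lesssim\lambda\lesssim1$. Such a zone has volume $O(\lambda^3)$ and wall area $O(\lambda)$, and its time scale is $\sqrt\ee\,\lambda^{\frac32}$. Its contributions to the space-time norms are therefore bounded as follows:
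$$
\begin{array}{l|ccc}
\text{pointwise bound}&L^\infty_tL^2&L^1_tL^2&L^2_tL^2\\ \hline
h^pE&\lambda^{p+\frac32}&\ee^{\frac12}\lambda^{p+3}&\ee^{\frac14}\lambda^{p+\frac94}\\
h^pEe^{-cd/\ell}&\ee^{\frac14}\lambda^{p+\frac14}&\ee^{\frac34}\lambda^{p+\frac74}&\ee^{\frac12}\lambda^{p+1}
\end{array}
$$
Note that $\kappa^{\frac32}=\sqrt\ee\,\kappa^{-2}=\ee^{\frac3{14}}$. Summing the first column for $U_0-M\bar u_\ee$ (which is supported in $h\le2\kappa$), for $U_1$ and for $B_0+B_1$, we get
\begin{equation}
\|U-M\bar u_\ee\|_{L^\infty_tL^2}\lesssim M\big(\kappa^{\frac32}+\sqrt\ee\,\kappa^{-2}+\ee^{\frac14}\big)\lesssim M\ee^{\frac3{14}}.\label{close}
\end{equation}

By Lemmas \ref{layer} and \ref{corr}, the residual of $U$ in \eqref{RF}, tested against $\varphi\in\cV$, equals
$$\int\pa_t(U_1+B_0+B_1)\cdot\varphi+\int\big(\n(U_0+U_1)+F-U\otimes U\big):\n\varphi+\int G\cdot\frac\varphi d.$$
Here $F$ and $G$ collect the errors of both layers. The table gives:
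\begin{itemize}
\item $|\pa_tU_1|\lesssim Mh^{-5}E$, so its norm in $L^1_tL^2$ is $O(M\sqrt\ee\,\kappa^{-2})$;
\item $|\pa_t(B_0+B_1)|\lesssim M\ee^{-\frac12}h^{-\frac32}Ee^{-cd/\ell}$, so its norm in $L^1_tL^2$ is $O(M\ee^{\frac14})$;
\item $|\n(U_0+U_1)|\lesssim Mh^{-2}E$, so its norm in $L^2_tL^2$ is $O(M\ee^{\frac14})$;
\item $|F|+|G|\lesssim Mh^{-3}Ee^{-cd/\ell}$, so their norms in $L^2_tL^2$ are $O(M\sqrt\ee\,\kappa^{-2})$.
\end{itemize}
By \eqref{Usup}, the norm of $U\otimes U$ in $L^2_tL^2$ is $O(M^2\ee^{\frac14})$. As $\gamma\le\frac1{28}$, all these quantities are $O(M\ee^{\frac3{14}})$.

We now take the inner product of the equation for $\de$ with $\de$. The Coriolis term vanishes, and the nonlinear terms that are not in the residual reduce to $\int(\de\cdot\n\de)\cdot U$. With the Hardy inequality $\|\de/d\|\lesssim\|\n\de\|$, we obtain
$$\frac{\mathrm d}{\mathrm dt}\|\de\|^2+\|\n\de\|^2\lesssim\|U\|_{L^\infty}^2\|\de\|^2+\rho_1\|\de\|+\rho_2^2,$$
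where $\|\rho_1\|_{L^1}+\|\rho_2\|_{L^2}\lesssim M\ee^{\frac3{14}}$. Moreover $\|U\|^2_{L^2_tL^\infty}\lesssim M^2\sqrt\ee\le1$. The Gronwall lemma and \eqref{close} at $t=0$ give
\begin{equation}
\sup_{t<\Te}\|\de(t)\|\lesssim\ee^{\frac3{14}-\gamma}+\|w_{0,\ee}\|.\label{energy}
\end{equation}

For small $\ee$ we have $|U|\le\ee^{-\frac13}$, hence $(|\ue|-\ee^{-\frac13})_+\le|\de|$. Since $\frac3{14}-\gamma\ge\frac16+\frac1{84}$, \eqref{energy} and $(H_1)$ imply \eqref{crit} with the exponent $\eta'=\frac12\min(\eta,\frac1{84})$. Taking $k=\lceil16/\eta'\rceil$ in $(H_2)$, Theorem \ref{Th3} gives $\Te=+\infty$. The convergence rate follows from \eqref{close} and \eqref{energy}. This proves Theorem \ref{Th1}. $\blacksquare$

\subsection{Proof of Theorem \ref{Th2}}\label{Sgen}

On a compact invariant neighbourhood of the support of $a_0$, the functions $h$ and $|n_3^\pm|$ are bounded below and the period is smooth. So the factor $\chi_0$ equals $1$ for small $\ee$, and all the weights are of order one. The fields $U_0$, $U_1$ and the boundary data of the layers vanish outside the columns above $\operatorname{supp}a_0$, and they extend smoothly by zero. The identity $\langle\dv Y\rangle=0$ follows from the Stokes formula between two neighbouring orbits. The rest of the proof is unchanged. $\blacksquare$

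\section{Proof of Theorem \ref{Th3}}\label{S3}

We write $u=\ue$ and $u_0=u_{0,\ee}$, and we set
$$N=\ee^{-\frac13},\qquad K=N^{1+\eta}.$$
The assumptions become $\|u_0\|_{C^j}\le C_0N^{3+j}$ and $\|(|u|-N)_+\|\le N^{-\frac12-3\eta}$. Constants may now depend on $k$.

\subsection{Vector fields and product estimates}

Let $\cX$ be a finite family of vector fields of the following three types.
\begin{itemize}
\item Tangential fields $\chi_1(d)\zeta(y)\pa_{y_i}$. The $y_i$ are local coordinates on $\pa D$, and the interiors of the sets $\{\zeta=1\}$ cover $\pa D$. The function $\chi_1$ equals $1$ on $[0,3d_0]$ and is supported in $[0,4d_0[$.
\item The field $\chi_2(d)\pa_d$, where $\chi_2$ equals $1$ on $[d_0,3d_0]$ and is supported in $]d_0/2,4d_0[$.
\item Interior fields $\chi_3\pa_{x_i}$, where $\chi_3$ equals $1$ on $\{d\ge5d_0/2\}$ and is supported in $\{d>2d_0\}$.
\end{itemize}
These fields act on each component of a vector. They are all tangent to $\pa D$, and $Xd=0$ on $\{d<d_0/2\}$. We set
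$$[v]_j=\sum_{X\in\cX}\sum_{i\le j}\|X^iv\|,\qquad[v]_{j,1}=\sum_{X\in\cX}\sum_{i\le j}\|X^iv\|_{H^1},$$
so that $[v]_j\lesssim[v]_{j-1,1}$ for $j\ge1$. Let $\Sigma_s=\{d=s\}$. Pure derivatives control Sobolev norms locally, and therefore
\begin{equation}
\int_0^{2d_0}\|v\|^2_{H^k(\Sigma_s)}\,\mathrm ds+\|v\|^2_{H^k(d>3d_0/2)}\lesssim[v]_k^2.\label{pure}
\end{equation}
For $\beta$ supported in $[0,4d_0]$, the trace inequality on the surfaces $\Sigma_s$ gives
\begin{equation}
\|\beta(d)w\|\lesssim\|\beta\|_{L^2(\R)}\|w\|^{\frac12}\|w\|_{H^1}^{\frac12}.\label{trace}
\end{equation}

\begin{lem}\label{point}
Let $v$ be smooth, with $\|(|v|-N)_+\|\le N^{-\frac12-3\eta}$, and set $\rho=K^{\frac32-k}[v]_k$. There is a function $\beta\ge0$ supported in $[0,2d_0]$ such that
$$|v|\le C(N+\rho)+\beta(d),\qquad\|\beta\|_{L^2(\R)}\lesssim N^{\frac12}+\rho.$$
\end{lem}

\textbf{Proof:} We apply the Sobolev inequality on discs of radius $1/K$ in $\Sigma_s$. As $|v|\le N+(|v|-N)_+$, it gives
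$$\|v\|_{L^\infty(\Sigma_s)}\lesssim N+K\|(|v|-N)_+\|_{L^2(\Sigma_s)}+K^{1-k}\|v\|_{H^k(\Sigma_s)}.$$
For $s\le2d_0$, let $\beta(s)$ be a suitable multiple of the last two terms. It is bounded as claimed thanks to \eqref{pure} and $KN^{-\frac12-3\eta}\le N^{\frac12}$. On $\{d\ge2d_0\}$, the same argument with balls gives
$$|v|\lesssim N+K^{\frac32}N^{-\frac12-3\eta}+\rho\lesssim N+\rho.\qquad\blacksquare$$

\begin{lem}\label{prod}
If $v$ is smooth and $|v|\le\Lambda+\beta(d)$, where $\Lambda$ is a constant and $\beta$ is supported in $[0,2d_0]$, then for $j\le k$,
$$[v\otimes v]_j\lesssim\Lambda[v]_j+\|\beta\|_{L^2(\R)}[v]_j^{\frac12}[v]_{j,1}^{\frac12}.$$
\end{lem}

\textbf{Proof:} Fix $X\in\cX$ with flow $\phi_s$, and define the maximal function
$$\cM w=\sup_{0<\theta\le1}\frac1{2\theta}\int_{-\theta}^\theta|w\circ\phi_s|\,\mathrm ds.$$
The Jacobians of $\phi_s$ are bounded above and below for $|s|\le2$. So the one-dimensional maximal theorem shows that $\cM$ is bounded on $L^2(D)$. As in \cite{Kin}, we have $|\n\cM w|\lesssim\cM(\n w)$, so $\cM$ is also bounded on $H^1(D)$.

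Along an orbit, for $0<i<l$ and $\theta\le1$, we have $|X^iv|\lesssim\theta^{-i}\cM v+\theta^{l-i}\cM(X^lv)$. Optimizing in $\theta$ gives the pointwise interpolation inequality of \cite{Ka}:
$$|X^iv|\lesssim(\cM v)^{1-\frac il}\big(\cM v+\cM(X^lv)\big)^{\frac il}.$$
By the Leibniz formula, for $l\le j$,
$$|X^l(v\otimes v)|\lesssim\cM v\,\big(\cM v+\cM(X^lv)\big).$$
The tangential and interior flows leave $\beta(d)$ invariant, and the normal flow acts on $d$ only. Hence $\cM v\le\Lambda+\tilde\beta(d)$, where $\tilde\beta$ is supported in $[0,4d_0]$ and $\|\tilde\beta\|_{L^2}\lesssim\|\beta\|_{L^2}$. We conclude with \eqref{trace}. $\blacksquare$

\subsection{Lifting of the initial data}

The field $u_0$ need not vanish on $\pa D$, so we first remove an initial layer. Its flux $2$-form is closed, and its pull-back to $\pa D$ vanishes. Integrating this form along the normals, we get in the collar
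$$u_0=\operatorname{curl}(d\,\Psi),\qquad\|\Psi\|_{C^j}\lesssim\|u_0\|_{C^j}.$$
Let $\theta$ and $\chi_4$ be cut-offs equal to $1$ near $0$, supported in $[0,d_0^2/4[$ and $[0,1[$ respectively. For $t>0$ we set
$$\underline u=\theta(t)\Big(u_0-\operatorname{curl}\big(\chi_4(d/\sqrt t)\,d\,\Psi\big)\Big),$$
and we extend $\underline u$ by zero for $t<0$. Then $\underline u(t)\in\cV$ for $t>0$, and $\underline u(t)\to u_0$ in $L^2$ as $t\to0^+$. The fields of $\cX$ commute with functions of $d/\sqrt t$ on $\{d<d_0/2\}$. Hence, for $t>0$,
$$|X^j\underline u|\lesssim\|u_0\|_{C^j},\qquad|X^j\n\underline u|+|X^j(d\,\pa_t\underline u)|\lesssim\|u_0\|_{C^{j+1}}\big(1+t^{-\frac12}\mathbf 1_{d<\sqrt t}\big),$$
and the last factor is square integrable on $]0,d_0^2[\times D$.

Fix $T<\Te$. On $]0,T[$, the field $u-\underline u$ coincides with the solution of the linear system \eqref{lin} of the appendix for
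$$F=\mathbf 1_{]0,T[}\,u\otimes u-\n\underline u,\qquad G=-d\,\big(\pa_t\underline u+\ee^{-1}e_3\wedge\underline u\big)\mathbf 1_{t>0}.$$
We define
$$\cY_j=N^{-j}\Big(\big\|[u]_{j,1}\big\|_{L^2(0,T)}+\sqrt\ee\,\big\|[u]_j\big\|_{L^6(0,T)}\Big),\qquad\mathcal Q_j=N^{-j}\big\|[u\otimes u]_j\big\|_{L^2(0,T)}.$$
The terms coming from $\underline u$ contribute $O(N^6)$ to each $\cF_j$ in Proposition \ref{Plin}. That proposition therefore gives, for $j\le k$ and uniformly in $T$,
\begin{equation}
\cY_j\lesssim N^7+N^{\frac12}\mathcal Q_0+\sum_{1\le i\le j}\mathcal Q_i.\label{Y}
\end{equation}
All these quantities are finite. Indeed $u$ is bounded on $]0,T]\times D$, so $\mathcal Q_0<\infty$. If $\cY_{j-1}<\infty$, then Lemma \ref{prod} with $\beta=0$ gives $\mathcal Q_j<\infty$, and \eqref{Y} gives $\cY_j<\infty$.

\subsection{End of the bootstrap argument}

Let $\rho(t)=K^{\frac32-k}[u(t)]_k$. The norm $\|\rho\|_{L^6(0,T)}$ is a continuous function of $T<\Te$ which vanishes at $T=0$. Assume that
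\begin{equation}
\|\rho\|_{L^6(0,T)}\le\ee.\label{boot}
\end{equation}
By Lemmas \ref{point} and \ref{prod}, at each time,
$$[u\otimes u]_j\lesssim N[u]_j+\big(N^{\frac12}+\rho\big)[u]_j^{\frac12}[u]_{j,1}^{\frac12}.$$
We take the $L^2$ norm in time, using the H\"older inequality with $\frac16+\frac1{12}+\frac14=\frac12$ for the term containing $\rho$.

For $j=0$, the energy equality and the Poincar\'e inequality bound the norms of $u$ in $L^2_tH^1$ and $L^6_tL^2$ by $C\|u_0\|$. So $\cY_0\lesssim N^3$ and $\mathcal Q_0\lesssim N^4$.

For $j\ge1$ we use $[u]_j\lesssim[u]_{j-1,1}$, which gains a factor $N$ in the weights, and we get
$$\mathcal Q_j\lesssim\cY_{j-1}+\cY_{j-1}^{\frac12}\cY_j^{\frac12}+\ee^{\frac34}\cY_j.$$
We insert this in \eqref{Y} and absorb the terms containing $\cY_j$ in the left-hand side. For small $\ee$, an induction on $j$ gives
$$\cY_j\lesssim N^7\qquad(j\le k).$$
The power of $N$ does not depend on $k$. As $K^{\frac32}\le N^3$ and $\eta k\ge16$,
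$$\|\rho\|_{L^6(0,T)}\le K^{\frac32-k}N^k\ee^{-\frac12}\cY_k\lesssim N^{3+\frac32+7-\eta k}\le N^{-\frac92}=\ee^{\frac32}.$$
For small $\ee$ this strictly improves \eqref{boot}, which therefore holds for all $T<\Te$.

Finally, Lemma \ref{point} and \eqref{trace} give
$$\|u\cdot\n u\|\lesssim(N+\rho)\|\n u\|+\big(N^{\frac12}+\rho\big)\|\n u\|^{\frac12}\|u\|_{H^2}^{\frac12}.$$
We test \eqref{RF} with the Stokes operator applied to $u$ and use its $H^2$ regularity. For $t>0$ this yields
$$\frac{\mathrm d}{\mathrm dt}\|\n u\|^2\lesssim\big(\ee^{-2}+\rho^4\big)\|\n u\|^2.$$
If $\Te$ were finite, $\rho^4$ would be integrable on $]0,\Te[$, and $\|\n u\|$ would stay bounded near $\Te$. This contradicts \eqref{blow}. $\blacksquare$

\section{Appendix: conormal estimates for the Stokes-Coriolis system}

\subsection{Statement of the result}

Let $F,G\in L^2(\R\times D)$ vanish for $t<0$. By the Hardy inequality and the energy method, there is a unique $v\in L^2(\R;\cV)$, vanishing for $t<0$, such that
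\begin{equation}
\frac{\mathrm d}{\mathrm dt}\int v\cdot\varphi+\int\n v:\n\varphi+\frac1\ee\int(e_3\wedge v)\cdot\varphi=\int F:\n\varphi+G\cdot\frac\varphi d\qquad(\varphi\in\cV).\label{lin}
\end{equation}
The next estimate says that each conormal derivative costs only $\ee^{-\frac13}$, although the Ekman layers are much thinner.

\begin{prop}\label{Plin}
Let $X$ be a smooth vector field on $\overline D$, tangent to $\pa D$. Let $\ee\le1$, $N=\ee^{-\frac13}$ and
$$\cF_j=N^{-j}\sum_{i\le j}\|X^i(F,G)\|_{L^2(\R\times D)}.$$
If $\cF_j<\infty$, then
$$N^{-j}\sum_{i\le j}\Big(\|X^iv\|_{L^2_tH^1}+\sqrt\ee\,\|X^iv\|_{L^6_tL^2}\Big)\le C\Big(N^{\frac12}\cF_0+\sum_{1\le i\le j}\cF_i\Big),$$
where $C$ depends only on $D$, $X$ and $j$.
\end{prop}

\subsection{Proof of Proposition \ref{Plin}}

Let $w=\hat v(\sigma)$ be the Fourier transform of $v$ in time. For almost every $\sigma$, it solves $b(w,\varphi)=f(\varphi)$ for all $\varphi$ in the complexification of $\cV$. Here $f$ is the transform of the right-hand side of \eqref{lin}, and
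$$b(w,\varphi)=i\sigma(w,\varphi)+(\n w,\n\varphi)+\ee^{-1}(e_3\wedge w,\varphi).$$
We set
$$|w|_\sigma^2=\|\n w\|^2+\mathbf 1_{|\sigma|\ge2/\ee}\,|\sigma|\,\|w\|^2.$$
Taking real and imaginary parts, we see that $|b(w,w)|\gtrsim|w|_\sigma^2$.

To avoid commutators with the pressure, we differentiate the problem with respect to a change of variables, in the spirit of \cite{An}. Let $\phi_s$ be the flow of $X$ and
$$T_sw=\det(D\phi_s)\,(D\phi_s)^{-1}\,w\circ\phi_s.$$
This group preserves $\cV$. Its generator $Z$ equals $X$ plus a smooth matrix, so the families $(Z^lw)_{l\le j}$ and $(X^lw)_{l\le j}$ have equivalent norms in $L^2$ and in $H^1$. We have
$$b_s(T_sw,\varphi)=f_s(\varphi),\qquad b_s=b(T_{-s}\cdot,T_{-s}\cdot),\quad f_s=f\circ T_{-s}.$$

After the change of variables $x\mapsto\phi_s(x)$, the coefficients of $b_s$ are smooth in $(s,x)$. The time derivative and the Coriolis force still give terms of order zero. So the derivatives of $b_s$ at $s=0$ satisfy
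\begin{equation}
|b^{(l)}(w,\varphi)|\lesssim\|\n w\|\|\n\varphi\|+\big(|\sigma|+\ee^{-1}\big)\|w\|\|\varphi\|.\label{bl}
\end{equation}
The quotient $d/(d\circ\phi_s)$ is smooth on $\overline D$. Hence $s\mapsto f_s$ is of class $C^j$ with values in $\cV'$, and for $l\le j$,
$$\|f^{(l)}\|_{\cV'}\lesssim\mu_l,\qquad\mu_l=\sum_{i\le l}\|X^i(\hat F,\hat G)(\sigma)\|.$$
By the Lax-Milgram theorem $b_s$ is invertible, so $s\mapsto T_sw$ is of class $C^j$ in $\cV$. Its derivatives $w_l=Z^lw$ belong to $\cV$ and satisfy
\begin{equation}
b(w_l,\varphi)=f^{(l)}(\varphi)-\sum_{i<l}\binom li\,b^{(l-i)}(w_i,\varphi).\label{diff}
\end{equation}
We take $\varphi=w_l$ and set $y_l=\sum_{i\le l}|w_i|_\sigma$. In particular $y_0\lesssim\mu_0$.

If $|\sigma|\ge2/\ee$, the right-hand side of \eqref{bl} is $O(|w|_\sigma|\varphi|_\sigma)$. So $y_l\lesssim\mu_l+y_{l-1}$.

If $|\sigma|<2/\ee$, we use that $Z$ is of order one: $\|w_i\|\lesssim y_{i-1}$ for $i\ge1$, while $\|w_0\|\lesssim y_0$. As $\ee^{-1}=N^3$, \eqref{bl} and \eqref{diff} give
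$$y_l\lesssim\mu_l+y_{l-1}+\big(N^3\,y_{l-1}\,y_{\max(l-2,0)}\big)^{\frac12}.$$

In both cases, $\tilde y_l=N^{-l}y_l$ satisfies
$$\tilde y_1\lesssim N^{-1}\mu_1+N^{\frac12}\tilde y_0,\qquad\tilde y_l\lesssim N^{-l}\mu_l+\tilde y_{l-1}+\tilde y_{l-2}\quad(l\ge2).$$
The second inequality is where the exponent $\frac13$ is used. By induction,
$$\tilde y_j\lesssim N^{\frac12}\mu_0+\sum_{1\le i\le j}N^{-i}\mu_i.$$
We take the $L^2$ norm in $\sigma$ and apply the Plancherel theorem, which gives the bound in $L^2_tH^1$. Since $\sqrt\ee\,(1+|\sigma|)^{\frac12}\|w_i\|\lesssim|w_i|_\sigma$, we also control $\sqrt\ee\,X^iv$ in $H^{\frac12}(\R;L^2)$. This space embeds in $L^6(\R;L^2)$, which ends the proof. $\blacksquare$

\end{document}
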